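\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\H{\mathbb H}
\def\G{\Gamma}\def\g{\gamma}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cH{\mathcal H}
\def\cL{\mathcal L}\def\P{\mathsf P}\def\B{\mathbf B}
\def\tr{\operatorname{tr}}\def\Lip{\operatorname{Lip}}
\newcommand{\gp}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Manhattan Hypersurfaces and Pressure Metrics]{Analytic Manhattan
Hypersurfaces and Pressure Metrics for Relatively Anosov Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
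We prove that the Manhattan hypersurface of a relatively Anosov group is real
analytic, and positively curved if the group is Zariski dense. In this
generality it was only known to be $C^1$. The representations being compared
may have different parabolic elements, and for pairs we find all the phase
transitions. We also show that entropy and intersection are analytic under
deformations that preserve the cusps, and we construct pressure metrics. An
example in $\H^4$ shows that preserving the set of parabolic elements is not
enough. No Markov coding is used.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be a finitely generated group. This paper studies how the growth of
$\G$ depends on a relatively Anosov representation. The basic examples of such
representations are geometrically finite actions on hyperbolic spaces. We
determine the regularity of Manhattan hypersurfaces, and we use it to put
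Riemannian metrics on deformation spaces.

Manhattan curves were introduced by Burger \cite{Bur}, and Sharp \cite{Sha}
proved that they are analytic for closed surfaces. Kao \cite{Kao} proved
analyticity for type-preserving pairs of finite area Fuchsian representations,
and extended McMullen's pressure metric \cite{McM} to punctured surfaces. These
results were carried over to cusped quasi-Fuchsian and Hitchin representations
in \cite{BCK,BCKM1,BCKM2}. All of this work on cusps rests on a countable Markov
coding of a Fuchsian group. For Anosov representations see \cite{BCLS}. No such
coding has been available for general relatively Anosov groups. There,
Canary, Zhang and Zimmer \cite{CZZ} proved strict convexity. Recently
Kim--Oh--Zimmer \cite{KOZ} and Reyes--Wang \cite{RW} proved $C^1$ regularity by
extending a method of Cantrell and Tanaka \cite{CT}.

We now fix notation. Let $\rho_i:\G\to{\rm SL}^\pm(n_i,\R)$, $1\le i\le m$, be
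relatively Anosov representations (Definition \ref{def:transverse}). Their
peripheral structures may differ. Put $d_i(\g)=\log\|\rho_i(\g)\|$, with the
Hilbert--Schmidt norm, and let $\ell_i(\g)$ be the logarithm of the spectral
radius of $\rho_i(\g)$. Write $d=(d_1,\dots,d_m)$ and
$\ell=(\ell_1,\dots,\ell_m)$. For a representation into ${\rm O}(n,1)$,
$d_i(\g)$ is the displacement of a base point of $\H^n$, up to a bounded error.
For a function $f$ on $\G$, the \emph{Poincar\'e series} is
\[
Q(f)=\sum_{\g\in\G}e^{-f(\g)}.
\]

\begin{defn}[Manhattan Hypersurface]
The \emph{Manhattan hypersurface} $\cC$ is the boundary of the convex set
$\cD=\{a\in\R^m:Q(a\cdot d)<\infty\}$. We also put
$N=\{v\in\R^m: v\cdot d\text{ is bounded on }\G\}$.
\end{defn}

Clearly $\cC$ is invariant under translation by $N$. An element of infinite
order is \emph{$\rho_i$-parabolic} if $\ell_i$ vanishes on it. We call it
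\emph{mixed} if it is parabolic for some, but not all, of the $\rho_i$. The
tuple is \emph{type-preserving} if it has no mixed elements.

\begin{thmx}\label{A}
Let $a\in\cC$ satisfy $a\cdot\ell(\g)\ne0$ for every mixed element $\g$. Then
near $a$ the hypersurface $\cC$ is real analytic, and the kernel of its second
fundamental form is $N$. The Poincar\'e series continues meromorphically to a
complex neighborhood of $a$, with a simple pole along the complexification of
$\cC$.
\end{thmx}

The hypothesis excludes finitely many hyperplanes. It holds whenever all $a_i$
are positive, and it holds on all of $\cC$ for a type-preserving tuple. Thus we
can strengthen the relatively Anosov theorems of \cite{KOZ,RW} as follows. The
terminology is that of \cite{KOZ}.

\begin{cor}\label{cor:growth}
Let $\G$ be a non-elementary relatively $\theta$-Anosov subgroup of a connected
semisimple real algebraic group. Its $\theta$-Manhattan hypersurface is real
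analytic. If $\G$ is Zariski dense, this hypersurface has definite second
fundamental form, and the growth indicator is real analytic on the interior of
the limit cone, with negative definite Hessian transversally to the rays.
\end{cor}

For pairs we can describe the whole curve. Let $\delta_i$ be the critical
exponent of $s\mapsto Q(sd_i)$. Put $Z_1=[\delta_1,\infty)\times\{0\}$ if some
$\rho_1$-parabolic element is mixed, and $Z_1=\emptyset$ otherwise. Define $Z_2$
symmetrically.

\begin{thmx}\label{B}
Let $m=2$. If $N\ne0$, then $\cC$ is a line. If $N=0$, then $\cC$ contains
$Z_1\cup Z_2$, and the rest of $\cC$ is real analytic with nowhere vanishing
curvature. The points where $\cC$ is not analytic are exactly the endpoints of
those rays $Z_i$ that are nonempty.
\end{thmx}

For Fuchsian representations, $N\neq0$ if and only if they are conjugate in
${\rm Isom}(\H^2)$. So the analyticity and strict convexity in
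\cite[Theorem A]{Kao} hold in the open quadrant for \emph{every} pair of
non-elementary Fuchsian representations of $\G$, whatever their areas and cusps.

We next let the representations move.

\begin{defn}\label{def:cusp}
Let $\rho_u$ be a real analytic family of representations, all Anosov relative
to one collection $\cH$. The family is \emph{cusp-preserving} if, for all $u,u'$
and all $H\in\cH$, we have $\tr\rho_u=\tr\rho_{u'}$ on $H$, and
$\log\|\rho_u\|-\log\|\rho_{u'}\|$ is bounded on $H$.
\end{defn}

This holds if the restrictions to each $H$ are conjugate. It also holds for
every connected type-preserving analytic family of geometrically finite
representations into ${\rm PSL}(2,\C)={\rm SO}_0(3,1)$, even if the shapes of
rank two cusps change. Indeed, elements of $H$ are then parabolic or of finite
order, and any two Euclidean norms on a lattice are comparable.

Take $m$ cusp-preserving families $\rho_{i,u}$ with the same $\cH$, fix
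$a\in\R^m$, and put $f_u=\sum a_i\log\|\rho_{i,u}\|$. The \emph{entropy} is
$\delta(u)=\inf\{s>0:Q(sf_u)<\infty\}$. Where it is finite, define the
\emph{intersection} and its renormalization by
\[
{\rm I}(u,u')=\lim_{s\downarrow\delta(u)}
\frac{\sum_\g f_{u'}(\g)e^{-sf_u(\g)}}{\sum_\g f_u(\g)e^{-sf_u(\g)}},
\qquad {\rm J}(u,u')=\frac{\delta(u')}{\delta(u)}\,{\rm I}(u,u').
\]
We will see that ${\rm I}$ is given by the slope of a Manhattan curve. So for
finite area surfaces it is the intersection number of \cite{Kao}. Put
$F_u=\delta(u)f_u$.

\begin{thmx}[The Pressure Metric]\label{C}
The set $\{\delta<\infty\}$ is open, and on it the following hold.
\begin{enumerate}
\item $\delta$ and ${\rm I}$ are real analytic. Moreover ${\rm J}(u,u')\ge1$,
with equality if and only if $F_u-F_{u'}$ is bounded.
\item The Hessian $\|\cdot\|_{\rm P}^2$ of ${\rm J}(u,\cdot)$ at $u$ is an
analytic semidefinite form. It vanishes on $\dot u$ if and only if the
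derivative $\dot F$ is bounded on $\G$.
\item Let $u_t$ be an analytic path, and let $(s,\chi_t(s))$, $0<s<1$, be the
Manhattan curve of $(F_{u_0},F_{u_t})$. Then
$\partial_t^2\chi_t(s)|_{t=0}=s(s-1)\|\dot u\|_{\rm P}^2$.
\item Suppose $\rho_{i,u}=\tau_i\circ\varrho_u$. Here $\varrho_u$ is an analytic
family of homomorphisms into a Zariski connected real algebraic group $G$ with
simple Lie algebra, and the $\tau_i$ are algebraic representations. If
$\cH\ne\emptyset$ and $\varrho_u(\G)$ is Zariski dense, then
$\|\dot u\|_{\rm P}=0$ if and only if $\dot\varrho$ is an infinitesimal
conjugation.
\end{enumerate}
\end{thmx}

Thus, in the presence of a cusp, every weight $a$ of finite entropy gives an
analytic Riemannian metric on each cusp-preserving manifold of Zariski dense
characters. For the case without cusps, see \cite{BCLS,Sam}. By Sullivan's
formula \cite{Sul}, the Hausdorff dimension of the limit set is analytic on every
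type-preserving analytic family of geometrically finite Kleinian groups. For
other work on Kleinian groups, by way of Markov maps, see \cite{AR,BCK,HS}.

One would like to assume only that the parabolic elements stay the same. The
resulting statement is false.

\begin{thmx}\label{D}
There is a real analytic, type-preserving family of geometrically finite
representations of the free group $F_2$ into ${\rm Isom}(\H^4)$ whose entropy is
discontinuous.
\end{thmx}

Our method is to cut a group element into pieces whose norms almost multiply.
The cuts are chosen at random, using a Lipschitz partition of unity. This gives
an exact renewal formula for $Q$ in terms of a quasi-compact operator, with no
need for a Markov property. Renewal formulas for orbit counting go back to Lalley
\cite{Lal}, who used a coding. Our argument needs only a gap at infinity, so it
also applies to some degenerate Kleinian groups (Proposition \ref{prop:deg}). We
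do not treat two degenerate groups with a common ending lamination.

Section 2 collects background. Section 3 constructs the operator and the
pressure. Section 4 finds where the gap at infinity holds, and Section 5 proves
Theorems \ref{A} and \ref{B}. The last section concerns deformations.

\section{Preliminary}

\subsection{Geometry}
A \emph{boundary} of $\G$ is an infinite compact metrizable space $M$ on which
$\G$ acts minimally as a convergence group. We use the following standard facts
(see \cite{Bow1}). The set $K=\G\sqcup M$ has a compact metrizable topology in
which $\G$ is discrete, open and dense. If $\g_n\to x\in M$ and
$\g_n^{-1}\to y\in M$, then the maps $\g_n$ converge to $x$ uniformly on compact
subsets of $K\setminus\{y\}$. Every pair $(x,y)\in M\times M$ arises in this way.
A continuous equivariant map between boundaries extends continuously by the
identity of $\G$.

\begin{defn}\label{def:transverse}
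A representation $\rho:\G\to{\rm SL}^\pm(n,\R)$ is \emph{transverse} with
boundary $M$ if there are continuous maps $\xi,\xi^*:M\to\mathbb P(\R^n)$ such
that
\begin{enumerate}
\item $\xi^*(y)\perp\xi(x)$ if and only if $x=y$;
\item $[\rho(\g_k)]\to[\xi(x)\xi^*(y)^{\sf T}]$ in
$\mathbb P({\rm End}\,\R^n)$ whenever $\g_k\to x$ and $\g_k^{-1}\to y$.
\end{enumerate}
It is \emph{Anosov relative to $\cH$} if $(\G,\cH)$ is relatively hyperbolic and
$M$ is the Bowditch boundary $\partial(\G,\cH)$; see \cite{ZZ}. Transverse
representations $\rho_i$ with boundaries $M_i$ are \emph{compatible} if some
boundary $M$ admits continuous equivariant maps $\pi_i:M\to M_i$.
\end{defn}

By (2), $\log\|\rho\|$ is proper, and loxodromic elements have proximal images.
Orbits of discrete linear groups grow at most exponentially, and $\G$ contains
free subgroups. Hence $0<\delta_i<\infty$.

Fix a compatible tuple, and put $K=\G\sqcup M$ and $|\g|=\sum_id_i(\g)>0$. The
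matrices
\[
S_i(\g)=\frac{\rho_i(\g)\rho_i(\g)^{\sf T}}{\|\rho_i(\g)\|^2},\qquad
S_i^*(\g^{-1})=\frac{\rho_i(\g)^{\sf T}\rho_i(\g)}{\|\rho_i(\g)\|^2}
\]
extend continuously to $K$. On $M$ they are the orthogonal projections onto
$\xi_i\circ\pi_i$ and $\xi_i^*\circ\pi_i$. Hence
\[
\gp yx=-\tfrac12\sum_i\log\tr\big(S_i^*(y)S_i(x)\big)
\]
is a continuous function $K\times K\to[0,\infty]$, and
\begin{equation}\label{eq:cancel}
|gx|=|g|+|x|-\gp{g^{-1}}x\qquad(g,x\in\G).
\end{equation}
We have $\gp yx=\infty$ exactly when $x,y\in M$ and $\pi_i(x)=\pi_i(y)$ for some
$i$. The fibers of $\pi_i$ are nowhere dense, since otherwise finitely many of
them would cover $M$. By compactness there is therefore $R_0$ such that
\begin{equation}\label{eq:R0}
\text{for each $x\in K$ there are $y,y'\in M$ with $\gp yx<R_0$ and
$\gp x{y'}<R_0$.}
\end{equation}

We call $g\in\G$ an \emph{$R$-cut} of $y\in K$ if $\gp{g^{-1}}{g^{-1}y}\le R$.
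The next lemma says that cuts are coarsely linearly ordered.

\begin{lem}\label{lem:cuts}
For each $R$ there are a finite set $E\subset\G$ and a number $T_0$ with the
following properties.
\begin{enumerate}
\item Let $h,g$ be $R$-cuts of $y$ with $|h|\le|g|$ and $k=h^{-1}g\notin E$. Then
$\gp{k^{-1}}{g^{-1}y}\le R+1$ and $|g|\ge|h|+1$. In particular, $y$ has at most
$(t+1)\#E$ $R$-cuts $g$ with $|g|\le t$.
\item If $|k|\ge T_0$, $\gp{h^{-1}}k\le R$ and $\gp{(hk)^{-1}}x\le R+2$, then
$\gp{h^{-1}}{kx}\le R+1$.
\end{enumerate}
\end{lem}

\begin{proof}
In each part, take a sequence of counterexamples with $k\to k^+\in M$ and
$k^{-1}\to k^-\in M$, along which all the points involved converge.

(1) Let $(g^{-1},g^{-1}y)\to(\alpha,\beta)$ and
$(h^{-1},h^{-1}y)\to(\alpha',\beta')$. The second pair is the image of the first
under $k$. Both $\gp\alpha\beta$ and $\gp{\alpha'}{\beta'}$ are at most $R$.
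Suppose $\alpha\ne k^-$. Then $\alpha'=k^+$, so $\beta'\ne k^+$, and so
$\beta=k^-$. Thus $\gp{g^{-1}}{k^{-1}}$ is bounded, and \eqref{eq:cancel} gives
$|h|-|g|\to\infty$, which is false. Hence $\alpha=k^-$, and
$\gp{k^{-1}}{g^{-1}y}\to\gp\alpha\beta\le R$. Also $\beta\ne k^-$, so
$\beta'=k^+$. Thus $\gp{h^{-1}}k$ is bounded and $|g|-|h|\to\infty$.

(2) The limit $\alpha$ of $h^{-1}$ satisfies $\gp\alpha{k^+}\le R$, so
$\alpha\ne k^+$ and $(hk)^{-1}\to k^-$. Then $x$ does not tend to $k^-$, so
$kx\to k^+$. Hence $\gp{h^{-1}}{kx}\to\gp\alpha{k^+}\le R$.
\end{proof}

\begin{defn}[Gap at Infinity]
Let $I(R,T)$ be the set of $\g\in\G$ that have no factorization $\g=hk$ with
$|h|,|k|\ge T$ and $\gp{h^{-1}}k\le R$. We say that $a\in\R^m$ has a \emph{gap at
infinity} if there are $R,\eta>0$ such that
\[
\sum_{\g\in I(R,T)}e^{-a\cdot d(\g)+\eta|\g|}<\infty\qquad\text{for every }T.
\]
\end{defn}

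This is modeled on strong positive recurrence, as defined by Schapira and Tapie
\cite{ST} and, for transverse groups, by Wen (see \cite{KOZ}). Our version
involves no flow. Note that $R$ may always be increased.

\subsection{Relatively Hyperbolic Groups}
Let $(\G,\cH)$ be relatively hyperbolic. We use the following results.
\begin{enumerate}
\item[(R1)] $\G$ acts properly on a proper geodesic hyperbolic space $X$ with
boundary $\partial(\G,\cH)$. There is an invariant, locally finite family of
disjoint open horoballs whose stabilizers are the conjugates of the members of
$\cH$, and $\G$ acts cocompactly on its complement, the \emph{thick part}
\cite{Bow2}.
\item[(R2)] For every exponential Floyd function that decays slowly enough, the
Floyd boundary of $\G$ is a boundary in our sense, and it maps continuously and
equivariantly to $\partial(\G,\cH)$ \cite{Kar,Ger}.
\item[(R3)] Adding to $\cH$ the maximal virtually cyclic subgroup that contains a
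given loxodromic element yields another relatively hyperbolic structure
\cite{Osi}.
\item[(R4)] If $(\G,\cH')$ is relatively hyperbolic and each member of $\cH$ is
conjugate into a member of $\cH'$, there is a continuous equivariant map
$\partial(\G,\cH)\to\partial(\G,\cH')$ \cite{Yan,MOY}.
\item[(R5)] If $\rho$ is Anosov relative to $\cH$, then each $H\in\cH$ is
finitely generated and virtually nilpotent, and all eigenvalues of elements of
$\rho(H)$ have modulus one \cite{ZZ}.
\end{enumerate}
By (R2), every tuple of relatively Anosov representations is compatible.

\subsection{Quasi-compact Operators}
We use Hennion's theorem \cite{Hen} in the following form. Let $\cL$ be a bounded
operator on a Banach space whose unit ball is totally bounded for a weaker norm
$\|\cdot\|_w$. If $\|\cL^n\varphi\|\le r_n\|\varphi\|+C_n\|\varphi\|_w$ for all
$n$, then the essential spectral radius of $\cL$ is at most
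$\liminf r_n^{1/n}$.

\section{A Renewal Model for Poincar\'e Series}

We treat deformations from the start. For Theorems \ref{A} and \ref{B} the reader
may take a constant family.

Let $\rho_{i,z}:\G\to{\rm SL}^\pm(n_i,\C)$ depend holomorphically on $z$ in a
ball $U\subset\C^k$ centered at $0$. For real $z$, we assume that these are real
transverse representations, compatible with one fixed $M$. We call the family
\emph{equicontinuous} if, in $\mathbb P({\rm End}\,\C^{n_i})$,
\begin{equation}\label{eq:equi}
\sup_{\g\in\G}{\rm dist}\big([\rho_{i,z}(\g)],[\rho_{i,0}(\g)]\big)\to0
\quad\text{as }z\to0\qquad(1\le i\le m).
\end{equation}
The symbols $d$, $|\cdot|$ and $\gp\cdot\cdot$ refer to $z=0$.

\begin{thm}[Analyticity of Pressure]\label{thm:P}
Suppose that the family is equicontinuous and that $a$ has a gap at infinity.
Then there is a Banach space $\B$ of complex functions on $\G$ such that each map
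$t\mapsto\log\|\rho_{i,t}\|$ is real analytic into $\B$ near $0$. There is also a
holomorphic function $\P$ on a ball about $f_0=a\cdot d$ in $\B$, real on real
functions. For real $f$ in this ball and real $v\in\B$, the following hold.
\begin{enumerate}
\item $Q(f)<\infty$ if and only if $\P(f)<0$. If $\P(f_0)=0$, then $(1-e^\P)Q$
extends to a holomorphic function near $f_0$ that is positive at $f_0$.
\item $D\P(f)[\,|\cdot|\,]\le-1$ and $D^2\P(f)[v,v]\ge0$.
\item If $\P(f)=0$, then $D\P(f)[v]=D^2\P(f)[v,v]=0$ if and only if $v$ is
bounded.
\end{enumerate}
\end{thm}

The proof takes up this section. Fix $R\ge R_0$ and $\eta$ as in the definition
of the gap, and put
\[
K_g=\{x\in K:\gp{g^{-1}}x<R+2\},\qquad K_g^+=\{x\in K:\gp{g^{-1}}x<R+3\}.
\]
These sets are open, and they meet $M$ by \eqref{eq:R0}.

\subsection{The Potentials}
Given a continuous pseudometric $\Delta$ on $K$, write
$\|\varphi\|_{\Lip}=\|\varphi\|_\infty+\Lip(\varphi)$. For $f:\G\to\C$ put
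$c_f(g,x)=f(g)+f(x)-f(gx)$. Let $\B$ be the Banach space of those $f$ for which
\[
\|f\|_\B=\sup_\g\frac{|f(\g)|}{|\g|}
+\sup_g\|c_f(g,\cdot)\|_{\Lip(K_g\cap\G)}<\infty .
\]
For $f\in\B$, the function $c_f(g,\cdot)$ extends continuously to $K_g$. So does
$\sigma_f(g,x)=f(g)-c_f(g,x)$, which equals $f(gx)-f(x)$ for $x\in\G$.

\begin{lem}\label{lem:metric}
After shrinking $U$, one can choose $\Delta$ so that the following hold.
\begin{enumerate}
\item For each $R'$ there are $c,C>0$ such that
$|\gp yx-\gp y{x'}|\le C\Delta(x,x')$ whenever $\gp yx\le R'$ and
$\Delta(x,x')\le c$. For each $g$, the function
$y\mapsto\gp{g^{-1}}{g^{-1}y}$ is Lipschitz on $K$.
\item The Lipschitz constant of $g:K_g^+\to K$ tends to $0$ as $|g|\to\infty$.
\item The map $t\mapsto\log\|\rho_{i,t}\|$ extends to a holomorphic map $U\to\B$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $i$. By \eqref{eq:equi}, we may assume that
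$|\tr(\rho_z(\g)\rho_z(\g)^{\sf T})|\ge\frac12\|\rho_z(\g)\|^2\ge1$ for all $\g$
and all $z\in U$. Then
\[
d_z(\g)=\tfrac12\log\tr\big(\rho_z(\g)\rho_z(\g)^{\sf T}\big)
\]
is holomorphic, has nonnegative real part, and equals $\log\|\rho_z(\g)\|$ for
real $z$. The Borel--Carath\'eodory inequality gives $|d_z(\g)|\le3d_0(\g)$ on
the ball of half the radius. The matrices $G_z(\g)=e^{-d_z(\g)}\rho_z(\g)$ are
holomorphic and uniformly bounded. So they are uniformly Lipschitz in $z$ on a
smaller ball.

Put $S_z(\g)=G_z(\g)G_z(\g)^{\sf T}$. If $\g_n\to x\in M$, then $S_z(\g_n)$
converges for real $z$. By Vitali's theorem it converges locally uniformly in
$z$. So, on a smaller ball, $S_z$ extends continuously to $K$, uniformly in $z$.
Shrink the ball once more, so that
\begin{equation}\label{eq:trace}
{\rm Re}\,\tr\big(G_z(g)S_z(x)G_z(g)^{\sf T}\big)\ge\tfrac12e^{-2(R+3)}
\qquad(g\in\G,\ x\in K_g^+).
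\end{equation}
This is possible because the trace is at least $e^{-2(R+3)}$ at $z=0$. Now define
\[
\Delta(x,x')=\max_i\sup_{z\in U}\|S_{i,z}(x)-S_{i,z}(x')\|.
\]

The first claim in (1) follows from the formula for $\gp yx$. The second holds
because
$\gp{g^{-1}}{g^{-1}y}=|g|+\frac12\sum_i\log\tr(\rho_i(g)^{-1}S_i(y)
\rho_i(g)^{-\sf T})$ is a smooth function of the $S_i(y)$.

For (2), write $G=G_z(g)$, $S=S_z(x)$ and $S'=S_z(x')$. Then
$S_z(gx)=GSG^{\sf T}/\tr(GSG^{\sf T})$. Therefore
\[
S_z(gx)-S_z(gx')=\frac{\beta_G(S-S',S')}{\tr(GSG^{\sf T})\tr(GS'G^{\sf T})},
\]
where $\beta_G(A,B)=GAG^{\sf T}\tr(GBG^{\sf T})-GBG^{\sf T}\tr(GAG^{\sf T})$. The
bilinear map $\beta_G$ vanishes when $G$ has rank one. So
$\beta_{G_z(g)}\to0$ as $|g|\to\infty$ for real $z$, and by Vitali's theorem
uniformly on $U$. Now apply \eqref{eq:trace}.

For (3), note that $c_{d_z}(g,x)=-\frac12\log\tr(GSG^{\sf T})$. By
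\eqref{eq:trace}, $\|d_z\|_\B$ is bounded on $U$. Each $d_z(\g)$ is holomorphic,
so Cauchy's estimates show that the Taylor series of $z\mapsto d_z$ converges in
$\B$.
\end{proof}

Let $\G_T=\{g:|g|\ge T\}$. We fix $T\ge R+3$ so large that, for $g\in\G_T$ and
$x,x'\in K_g$,
\begin{equation}\label{eq:contract}
\Delta(gx,gx')\le\tfrac12\Delta(x,x'),\qquad
\Delta(gx,M)\le\tfrac12\Delta(x,M).
\end{equation}
The second inequality also follows from Lemma \ref{lem:metric}(2), because
$\Delta(x,M\cap K_g^+)\le C\Delta(x,M)$ with $C$ independent of $g$. Indeed, if
$\Delta(x,M)$ is small, a nearest point of $M$ lies in $K_g^+$ by Lemma
\ref{lem:metric}(1). Otherwise we use any point of $M\cap K_g$.

\subsection{The Partition of Unity}

\begin{lem}\label{lem:partition}
There are functions $p_g:K\to[0,1]$, for $g\in\G_T$, and $r:\G\to[0,1]$, such
that
\begin{enumerate}
\item $r(y)+\sum_gp_g(g^{-1}y)=1$ for all $y\in\G$;
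\item $\{p_g>0\}=K_g$;
\item $\sum_g\|p_g\|_{\Lip}e^{-f_0(g)+\eta|g|/2}$ and
$\sum_yr(y)e^{-f_0(y)+\eta|y|/2}$ are finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\kappa:[0,\infty]\to[0,1]$ equal $1$ on $[0,R+1]$, vanish on $[R+2,\infty]$,
and be affine in between. Enumerate $\G_T$ in an order $\prec$ along which $|g|$
is nondecreasing. Put
\[
u_g(y)=\kappa\big(\gp{g^{-1}}{g^{-1}y}\big),\qquad
q_g=u_g\prod_{h\prec g}(1-u_h),\qquad r_0=\prod_{g\in\G_T}(1-u_g).
\]
For $y\in\G$, only finitely many $u_g(y)$ are nonzero, and
$r_0(y)+\sum_gq_g(y)=1$. If $y\notin I(R,T)$, then some $u_g(y)$ equals $1$, so
$r_0(y)=0$.

Let $T'=\max(T,T_0)$, with $T_0$ from Lemma \ref{lem:cuts}. We claim that
$q_g=0$ unless $g\in I(R,T')$. Suppose $g=hk$ with $|h|,|k|\ge T'$ and
$\gp{h^{-1}}k\le R$. Then $h\prec g$ by \eqref{eq:cancel}. By Lemma
\ref{lem:cuts}(2), $u_h(gx)=1$ for all $x\in K_g$. This proves the claim.

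Next we show that $x\mapsto q_g(gx)$ is $C|g|$-Lipschitz on $K$. The factor
$u_g(gx)=\kappa(\gp{g^{-1}}x)$ is uniformly Lipschitz and vanishes off $K_g$. So
it suffices to compare points $x,x'\in K_g$ with $\Delta(x,x')$ small. Apply
Lemma \ref{lem:cuts}(1) with $R+2$ in place of $R$. At most $C|g|$ elements
$h\prec g$ have $u_h(gx)$ or $u_h(gx')$ nonzero. Suppose $u_h(gx)\ne0$, and put
$k=h^{-1}g$. The same lemma shows that $k\in E$ or $\gp{k^{-1}}x\le R+3$. In both
cases $\gp{k^{-1}}x$ is uniformly bounded. Now $u_h(gx)=\kappa(\gp{h^{-1}}{kx})$,
and by \eqref{eq:cancel} and continuity,
\[
\gp{h^{-1}}{kx}=\gp{h^{-1}}k+\gp{g^{-1}}x-\gp{k^{-1}}x .
\]
So Lemma \ref{lem:metric}(1) gives $|u_h(gx)-u_h(gx')|\le C\Delta(x,x')$. Summing
over $h$ gives the required bound.

Finally we arrange (2). Choose $\epsilon_g>0$ such that
$\sum\epsilon_g\le\frac12$ and
$\sum\epsilon_g(\|u_g\|_{\Lip}+e^{|g|^2})<\infty$. Put $w=\sum\epsilon_gu_g$ and
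\[
p_g(x)=\big(1-w(gx)\big)q_g(gx)+\epsilon_gu_g(gx),\qquad r=(1-w)r_0 .
\]
Then (1) and (2) hold. We use the following observation here and below. If
$\varphi$ is Lipschitz on $K$ and vanishes off $K_g$, and $\varphi'$ is defined
on $K_g$, then the extension of $\varphi\varphi'$ by zero satisfies
$\|\varphi\varphi'\|_{\Lip}\le\|\varphi\|_{\Lip}\|\varphi'\|_{\Lip(K_g)}$.
With \eqref{eq:contract}, this gives
$\|p_g\|_{\Lip}\le C|g|\mathbf 1_{I(R,T')}(g)+C\epsilon_g$. So (3) follows from
the gap at infinity.
\end{proof}

Define
\[
\cL_f\varphi(x)=\sum_{g\in\G_T}p_g(x)e^{-\sigma_f(g,x)}\varphi(gx),\qquad
\omega_f(\varphi)=\sum_{y\in\G}r(y)e^{-f(y)}\varphi(y).
\]
By Lemma \ref{lem:partition}(3) and \eqref{eq:contract}, these series converge
normally for $\|f-f_0\|_\B<\eta/2$. So $\cL_f$ is a bounded operator on
$\Lip(K)$, $\omega_f$ is a bounded functional, and both are holomorphic in $f$.

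\begin{lem}[Renewal Formula]\label{lem:renewal}
For every real function $f$ on $\G$, we have
$Q(f)=\sum_{n\ge0}\omega_f(\cL_f^n1)$ in $[0,\infty]$.
\end{lem}

\begin{proof}
Only the values of $\cL_f^n1$ on $\G$ enter, and these make sense for any $f$.
Consider the Markov chain on $\G$ that moves from $y$ to $g^{-1}y$ with
probability $p_g(g^{-1}y)$, and stops with probability $r(y)$. Each move lowers
$|\cdot|$ by at least $T-R-2\ge1$, so the chain always stops. Expanding the
definitions, we see that the coefficient of $e^{-f(y)}$ in $\omega_f(\cL_f^n1)$
is the probability that the chain started at $y$ stops after exactly $n$ moves.
These probabilities sum to $1$.
\end{proof}

In particular, $r$ is not identically zero.

\subsection{The Pressure}

\begin{prop}\label{prop:PF}
Let $f$ be real with $\|f-f_0\|_\B<\eta/2$. The spectral radius $\lambda$ of
$\cL=\cL_f$ is an isolated, algebraically simple eigenvalue. It has a strictly
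positive eigenfunction $\psi$.
\end{prop}

\begin{proof}
We first show:
\begin{equation}\label{eq:positive}
\text{if $\varphi\ge0$ is continuous and $\varphi|_M\ne0$, then $\cL\varphi>0$ on
$K$.}
\end{equation}
Let $\varphi(\zeta)>0$ with $\zeta\in M$, and let $x\in K$. Choose $y\in M$ with
$\gp yx<R_0$; then $y\ne x$. Choose $g_n\to\zeta$ with $g_n^{-1}\to y$. For large
$n$ we have $x\in K_{g_n}$ and $\varphi(g_nx)>0$. This proves
\eqref{eq:positive}. In particular, $\lambda:=\lim\|\cL^n1\|_\infty^{1/n}$ is
positive.

Write $\cL^n\varphi(x)=\sum_{\mathbf g}W_{\mathbf g}(x)\varphi(\mathbf gx)$, a
sum over words of length $n$ in $\G_T$. Here $W_{\mathbf g}\ge0$ and
$C_n=\sum\|W_{\mathbf g}\|_{\Lip}$ is finite. If $W_{\mathbf g}(x)$ and
$W_{\mathbf g}(x')$ are both positive, then
$\Delta(\mathbf gx,\mathbf gx')\le2^{-n}\Delta(x,x')$. The difference of the
corresponding terms of the sum is at most
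\[
\min\big(W_{\mathbf g}(x),W_{\mathbf g}(x')\big)\,
|\varphi(\mathbf gx)-\varphi(\mathbf gx')|
+|W_{\mathbf g}(x)-W_{\mathbf g}(x')|\,\|\varphi\|_\infty .
\]
Hence
$\Lip(\cL^n\varphi)\le2^{-n}\|\cL^n1\|_\infty\Lip(\varphi)+C_n\|\varphi\|_\infty$.
By Hennion's theorem, the essential spectral radius is at most $\lambda/2$.

The spectral radius is at least $\lambda$, so it is the modulus of an eigenvalue.
No eigenvalue has modulus above $\lambda$, by the definition of $\lambda$. So the
spectral radius is $\lambda$. Let $\varphi$ be an eigenfunction for an eigenvalue
of modulus $\lambda$, with $\|\varphi\|_\infty=1$. For $s>\lambda$,
\[
(s-\cL)^{-1}1=\sum_ns^{-n-1}\cL^n1\ge|\varphi|/(s-\lambda).
\]
Thus the left side has a pole at $\lambda$. Its leading Laurent coefficient is a
nonzero eigenfunction $\psi\ge0$ with eigenvalue $\lambda$.

Every such eigenfunction is strictly positive. Indeed, if $\psi|_M=0$, then the
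second inequality in \eqref{eq:contract} gives
$\lambda^n\psi=\cL^n\psi\le C2^{-n}\|\cL^n1\|_\infty$, so $\psi=0$. Hence
$\psi|_M\ne0$, and \eqref{eq:positive} applies.

If $\psi'$ is another real eigenfunction for $\lambda$, then
$\psi'-\min(\psi'/\psi)\,\psi$ is nonnegative and has a zero. So it vanishes
identically. Finally, $\|\cL^n\varphi\|_\infty\le C\lambda^n\|\varphi\|_\infty$
because $\psi>0$, so there is no Jordan block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
By analytic perturbation theory, the simple eigenvalue of $\cL_{f_0}$ continues
to an eigenvalue $e^{\P(f)}$, with eigenfunction $\psi_f$ and spectral projector
$\Pi_f$, all holomorphic on a small ball. For real $f$ we may take $\psi_f$ real,
hence positive. Then $\cL_f^n1\asymp e^{n\P(f)}$ uniformly, and $e^{\P(f)}$ is
the spectral radius. Lemma \ref{lem:renewal} gives
$Q(f)\asymp\sum_ne^{n\P(f)}$, which proves the first claim of (1).

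For real $f$ with $\P(f)<0$, we have $Q(f)=\omega_f((1-\cL_f)^{-1}1)$. If
$\P(f_0)=0$, then $(1-\cL_f)^{-1}-(1-e^{\P(f)})^{-1}\Pi_f$ is holomorphic near
$f_0$. So $(1-e^\P)Q$ extends holomorphically. It is bounded below at real points
with $\P<0$, and by (2) such points accumulate at $f_0$.

Now we prove (2). Put $f_s=f+sv$ and
\[
\theta_s(g,x)=-\sigma_{f_s}(g,x)-\P(f_s)+\log\psi_{f_s}(gx)-\log\psi_{f_s}(x),
\]
so that $\sum_gp_g(x)e^{\theta_s(g,x)}=1$. The weights $p_ge^{\theta_0}$ define a
Markov operator on $C(M)$. Let $\nu$ be a stationary probability measure for it.
It has full support in $M$ by \eqref{eq:positive}. Define a probability measure
on $\G_T\times M$ by $\mu=p_g(x)e^{\theta_0(g,x)}d\nu(x)$. Then
$\int(k(gx)-k(x))\,d\mu=0$ for every continuous $k$.

Differentiate the identity $\sum_gp_ge^{\theta_s}=1$ twice at $s=0$, which normal
convergence allows. We get $\int\dot\theta\,d\mu=0$ and
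$\int(\ddot\theta+\dot\theta^2)\,d\mu=0$. With
$k=\partial_s\log\psi_{f_s}|_{s=0}$, these read
\begin{align*}
D\P(f)[v]&=-\int\sigma_v\,d\mu,\\
D^2\P(f)[v,v]&=\int\big(\sigma_v(g,x)+D\P(f)[v]+k(x)-k(gx)\big)^2d\mu .
\end{align*}
Since $\sigma_{|\cdot|}(g,x)\ge T-R-2\ge1$ on $K_g$, (2) follows.

If both derivatives vanish, then $\sigma_v(g,x)=k(gx)-k(x)$ for all $g\in\G_T$
and all $x$ in the nonempty set $K_g\cap M$. So $v(g)=\sigma_v(g,x)+c_v(g,x)$ is
bounded. Conversely, suppose $v$ is bounded and $\P(f)=0$. Then $Q(f+sv)=\infty$,
while $Q(f+sv+\varepsilon|\cdot|)<\infty$ for $\varepsilon>0$. By (1),
$\P(f+sv)=0$ for all small $s$. This proves (3).
\end{proof}

\section{Phase Transitions}

In this section the $\rho_i$ are relatively Anosov. Let $\cH$ contain one
representative of each conjugacy class of subgroups that are peripheral for at
least one $\rho_i$.

\begin{lem}\label{lem:common}
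The pair $(\G,\cH)$ is relatively hyperbolic. Each $H\in\cH$ is either peripheral
for every $\rho_i$, or is virtually cyclic with all its elements of infinite
order mixed. If $x_n,y_n\in\G$ and $\gp{x_n}{y_n}\to\infty$, then along a
subsequence $x_n$ and $y_n$ converge to the same point of $\partial(\G,\cH)$.
\end{lem}

\begin{proof}
An infinite virtually nilpotent subgroup of a convergence group is elementary. So
it is either parabolic, or virtually cyclic with all its elements of infinite
order loxodromic. By (R5), it follows that each $H\in\cH$ is a maximal virtually
nilpotent subgroup of $\G$. Hence, in any relatively hyperbolic structure with
virtually nilpotent peripheral subgroups, $H$ is either peripheral or the maximal
virtually cyclic subgroup containing a loxodromic element. This proves the second
claim. The first follows by starting from the structure of $\rho_1$ and applying
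(R3) repeatedly. For the last, limits of $x_n$ and $y_n$ in $K$ have the same
image in some $M_i$, and $M_i$ maps to $\partial(\G,\cH)$ by (R4).
\end{proof}

Call $W\subset\G$ \emph{cuspidal} if it is a union of finitely many elements and
finitely many sets $gHg'$ with $H\in\cH$.

\begin{lem}\label{lem:factor}
There is $R$ such that for each $T$ there is a cuspidal set $W\supset I(R,T)$
with the following property. Every $\g\notin W$ is a product $g_1\cdots g_k$ with
$g_j\in W$, $|g_j|\ge T$ and $\gp{g_j^{-1}}{g_{j+1}}\le R$.
\end{lem}

\begin{proof}
Take $X$ as in (R1) and a point $o$ in the thick part. Choose $D$ such that the
thick part lies within distance $D$ of $\G o$. By Lemma \ref{lem:common}, there
is $R$ such that $\gp xy\le R$ whenever the Gromov product $(xo\,|\,yo)_o$ is at
most $3D$. Choose $L$ such that ${\rm dist}(o,go)\ge L-2D$ implies $|g|\ge T$.

On a geodesic $[o,\g o]$, put $x_0=o$. Let $x_{j+1}$ be the first thick point
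after $x_j$ that is at distance at least $L$ from both $x_j$ and $\g o$. If there
is none, put $x_{j+1}=\g o$ and $k=j+1$, and stop. Choose $h_j\in\G$ with
${\rm dist}(h_jo,x_j)\le D$, $h_0=1$ and $h_k=\g$. Put $g_j=h_{j-1}^{-1}h_j$.

Either $[x_{j-1},x_j]$ has length at most $2L$, or it lies in a single horoball
once its initial and terminal pieces of length $L$ are removed. In the second
case some horoball comes within $L+D$ of both $o$ and $g_jo$. Only finitely many
horoballs come within $L+D$ of $o$. So all the $g_j$ lie in a cuspidal set $W$
that depends only on $L$.

If $\g\notin W$, then $k\ge2$ and all the segments have length at least $L$. Thus
$|g_j|\ge T$ and $|g_2\cdots g_k|\ge T$. By the choice of $R$, both
$\gp{g_j^{-1}}{g_{j+1}}$ and $\gp{g_1^{-1}}{g_2\cdots g_k}$ are at most $R$. In
particular, $\g\notin I(R,T)$.
\end{proof}

Put $\cD_H=\{a:\sum_{p\in H}e^{-a\cdot d(p)}<\infty\}$. The next lemma adapts the
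ping-pong argument of Dal'bo, Otal and Peign\'e \cite{DOP}. The one after it
follows the use of resolution of singularities in \cite{CZZ}.

\begin{lem}\label{lem:DOP}
For each $H\in\cH$ we have $\overline\cD\subset\cD_H$.
\end{lem}

\begin{proof}
Let $\zeta\in\partial(\G,\cH)$ be the point fixed by $H$. Choose $b\in\G$ with
$b\zeta\ne\zeta$, and a compact neighborhood $V$ of $b\zeta$ in
$\G\sqcup\partial(\G,\cH)$ that omits $\zeta$. As $p\to\infty$ in $H$, we have
$pV\to\zeta$ and $(bp)^{-1}\to\zeta$. So for all $p$ outside a finite set,
$bpV\subset V$, and by Lemma \ref{lem:common},
\[
|d_i(bpx)-d_i(p)-d_i(x)|\le C\qquad(x\in V\cap\G,\ 1\le i\le m).
\]
Only finitely many $p\in H$ satisfy $pV\cap V\ne\emptyset$. So a greedy coloring
splits this cofinite subset of $H$ into finitely many sets $A$, in each of which
the translates $pV$ are disjoint.

Fix $x\in V\cap\G$. For each $n$, the elements $bp_1\cdots bp_nx$ with $p_j\in A$
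are distinct. Hence
\[
Q(a\cdot d)\ge e^{-a\cdot d(x)}
\Big(e^{-C\|a\|_1}\sum_{p\in A}e^{-a\cdot d(p)}\Big)^n\qquad\text{for all }n.
\]
So $\sum_Ae^{-a\cdot d(p)}\le e^{C\|a\|_1}$ for $a\in\cD$. By Fatou's lemma, the
same bound holds on $\overline\cD$.
\end{proof}

\begin{lem}\label{lem:open}
If $H$ is peripheral for every $\rho_i$, then $\cD_H$ is open.
\end{lem}

\begin{proof}
Passing to a subgroup of finite index does not change $\cD_H$. So by (R5) we may
assume that $H$ is torsion-free nilpotent, and that each $\rho_i(H)$ has Zariski
connected closure. This closure is the direct product of a torus and a unipotent
group. The semisimple parts of the $\rho_i(p)$ commute and have eigenvalues of
modulus one, so they are bounded. The unipotent parts define a homomorphism
$v_i$ on $H$. It extends to the Malcev completion $\exp(\R^k)$ of $H$, and it is
polynomial in exponential coordinates.

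Let $R_i(Y)=\|v_i(\exp Y)\|^2$, a polynomial with $R_i\ge1$. The group $H$ is a
cocompact lattice in its Malcev completion, and Haar measure is $dY$. Hence
\[
a\in\cD_H\iff\int_{\R^k}\prod_iR_i(Y)^{-a_i/2}\,dY<\infty .
\]
By Hironaka's theorem \cite{Hir}, there is a smooth compact modification of
$\R\mathbb P^k$ on which the rational functions $R_i$ and the form $dY$ are, in
suitable local coordinates, Laurent monomials times units. Cover it by finitely
many such charts. The integral is then finite exactly when finitely many affine
functions of $a$, the exponents of the integrand, all exceed $-1$. This is an
open condition.
\end{proof}

\begin{thm}[Phase Transition]\label{thm:gap}
If $a\in\overline\cD$ and $a\cdot\ell(\g)\ne0$ for every mixed $\g$, then $a$ has
a gap at infinity.
\end{thm}

\begin{proof}
We claim that $a$ is an interior point of each $\cD_H$. If $H$ is peripheral for
all the $\rho_i$, this follows from Lemmas \ref{lem:DOP} and \ref{lem:open}.
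Otherwise $H$ has a subgroup $\langle p\rangle$ of finite index with $p$ mixed,
and $d(p^{\pm n})=n\ell(p^{\pm1})+O(\log n)$. Lemma \ref{lem:DOP} gives
$a\cdot\ell(p^{\pm1})\ge0$, and by hypothesis both inequalities are strict. This
proves the claim.

Choose $\eta>0$ with $a-\eta(1,\dots,1)\in\cD_H$ for all $H$. Then
$e^{-a\cdot d+\eta|\cdot|}$ is summable over every cuspidal set. Now apply Lemma
\ref{lem:factor}.
\end{proof}

\section{Manhattan Hypersurfaces, Critical Exponents, and Rigidity}

\begin{thm}\label{thm:local}
For any compatible tuple of transverse representations, the conclusions of
Theorem \ref{A} hold at every point $a\in\cC$ that has a gap at infinity.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:P} to the constant family. Near $a$, the set $\cD$ is
given by $\P(a'\cdot d)<0$. This function of $a'$ is analytic, and its derivative
in the direction $(1,\dots,1)$ is nonzero. So $\cC$ is locally its zero set, and
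it is an analytic hypersurface. The second fundamental form is a nonzero multiple
of the restriction of $D^2\P$ to $\ker D\P$. Its kernel is $N$ by parts (2) and
(3) of Theorem \ref{thm:P}. Part (1) gives the meromorphic continuation.
\end{proof}

Theorem \ref{A} follows from Theorems \ref{thm:gap} and \ref{thm:local}.

\begin{proof}[Proof of Corollary \ref{cor:growth}]
For $\alpha\in\theta$, let $\tau_\alpha$ be the Tits representation, whose
highest weight is a positive multiple of the fundamental weight $\omega_\alpha$.
The restrictions $\tau_\alpha|_\G$ form a type-preserving relatively Anosov tuple
\cite{ZZ}. Up to a bounded error, $\log\|\tau_\alpha\|$ is that multiple of
$\omega_\alpha$, evaluated on the Cartan projection. So the $\theta$-Manhattan
hypersurface is a linear image of $\cC$, and Theorem \ref{A} applies everywhere.

If $\G$ is Zariski dense, its limit cone has nonempty interior \cite{Ben}, so
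$N=0$. The Gauss map of $\cC$ is then a local analytic diffeomorphism. By Quint's
duality (see \cite{Qui,KOZ}), the growth indicator $\Psi$ is concave, and
$\overline\cD$ is the set of linear forms that dominate it. So for $w$ in the
interior of the limit cone, $\Psi(w)=\min_{\phi\in\cC}\phi(w)$. The minimum is
attained at the point $\phi_w$ whose inward normal has direction $w$. Hence
$d\Psi_w=\phi_w$ is analytic in $w$, and the kernel of its differential is
$\R w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $N\ne0$, then $\cD$ is a half-plane. So assume $N=0$. We first show that
$\overline\cD$ meets the first axis in $[\delta_1,\infty)\times\{0\}$. Suppose
$(s_0,0)\in\overline\cD$ with $s_0<\delta_1$. Then $(s,b)\in\cD$ for all $s>s_0$
and $b>0$.

Apply Section 3 to $\rho_1$ alone, with $f_0=\delta_1d_1$. Choose
$s\in(s_0,\delta_1)$ close to $\delta_1$, so that $\P(sd_1)>0$. Keep only a large
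finite set of terms $g$ in $\cL_{sd_1}$. The resulting operator $\cL'$ satisfies
$\cL'\psi\ge\lambda'\psi$ for some $\lambda'>1$, where $\psi=\psi_{sd_1}$. For
the terms kept, $d_2(gx)-d_2(x)\le d_2(g)\le C$. So Lemma \ref{lem:renewal} gives
$Q(sd_1+bd_2)\ge c\sum_n(\lambda'e^{-bC})^n$ for some $c>0$. This is infinite for
small $b>0$, a contradiction.

If some $\rho_1$-parabolic element $p$ is mixed, then the series over
$\langle p\rangle$ diverges for $b<0$. So $\cD\subset\{b\ge0\}$, and $\cC$ meets
the first axis exactly in $Z_1$. An analytic curve cannot meet a line in a
half-open segment, so $\cC$ is not analytic at $(\delta_1,0)$. Near the other
points of $Z_1$, it coincides with the axis. The same holds for $Z_2$. Every
point of $\cC\setminus(Z_1\cup Z_2)$ satisfies the hypothesis of Theorem \ref{A}.
\end{proof}

\begin{rem}[Rigidity]
By Theorem \ref{B}, the critical exponent of $d_1+d_2$ is at most
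$\delta_1\delta_2/(\delta_1+\delta_2)$, with equality if and only if $N\ne0$.
This is the Bishop--Steger inequality, with no assumption on the cusps. For
Fuchsian representations with $N\ne0$, the image of $(\rho_1,\rho_2)$ is not
Zariski dense \cite{Ben}. By Goursat's lemma it lies in the graph of an
automorphism of ${\rm PSL}(2,\R)$. So $\rho_1$ and $\rho_2$ are conjugate in
${\rm Isom}(\H^2)$.
\end{rem}

Theorem \ref{thm:local} also applies to some groups that are not geometrically
finite.

\begin{prop}\label{prop:deg}
Let $\G$ be a non-elementary hyperbolic group. Let
$\rho_1,\rho_2:\G\to{\rm Isom}(\H^n)$ be discrete and faithful, with
Cannon--Thurston maps from $\partial\G$ to their limit sets. Suppose that no two
distinct points are identified by both maps. Then the conclusions of Theorem
\ref{A} hold at every point of $\cC$ in the open quadrant.
\end{prop}

For example, $\rho_1$ may be a Fuchsian representation of a closed surface group,
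and $\rho_2$ any discrete faithful representation of that group into
${\rm PSL}(2,\C)$ without parabolics \cite{Mj}.

\begin{proof}
The pair is compatible with $M=\partial\G$. We show that each $(a,b)$ with
$a,b>0$ has a gap at infinity. Let $1=g_0,\dots,g_k=\g$ be a word geodesic, and
put $c_i(j)=c_{d_i}(g_j,g_j^{-1}\g)$. Up to a bounded error, $c_i(j)$ is twice
the distance from $\rho_i(g_j)o$ to $[o,\rho_i(\g)o]$. It changes by a bounded
amount when $j$ increases by one. The pairs $(g_j^{-1},g_j^{-1}\g)$ do not
accumulate on the diagonal of $\partial\G$. So the hypothesis and compactness
give a uniform bound $\min(c_1(j),c_2(j))\le R_1$.

Let $R$ be large and $\g\in I(R,T)$. Then $c_1(j)+c_2(j)>R$, except for $O_T(1)$
indices at the two ends. So the same one of the two, say $c_1$, is at most $R_1$
throughout the remaining range, and $c_2\ge R-R_1$ there. By discreteness, the
bound on $c_1$ gives $k\le Cd_1(\g)+O_T(1)$, with $C$ independent of $R$.
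Projection to a geodesic segment contracts strongly far from it. So the bound on
$c_2$ gives $d_2(\g)\le\varepsilon_Rk+O_T(1)$, where $\varepsilon_R\to0$ as
$R\to\infty$.

Take $\eta=\frac12\min(a,b)$. For large $R$ we get
$ad_1(\g)+bd_2(\g)-\eta|\g|\ge nd_2(\g)-O_T(1)$, and $Q(nd_2)<\infty$. The case
with the indices exchanged is the same.
\end{proof}

\section{The Pressure Metric}

\subsection{The Thermodynamic Mapping}
Work in a chart centered at a given parameter. Since $\G$ is finitely generated,
an analytic family $\rho_t$ extends to a holomorphic family $\rho_z$ on a ball.
Condition \eqref{eq:equi} is similar to the notion of stability in \cite{DD}. The
second half of the next proof is a soft form of the avalanche principle
\cite{DK}.

\begin{prop}\label{prop:equi}
A cusp-preserving family is equicontinuous. Moreover, for each cuspidal set $W$
there is $C$ such that, for all small $z$,
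\begin{equation}\label{eq:cusp}
\|\rho_z(p)-\rho_0(p)\|\le C|z|\,\|\rho_0(p)\|\qquad(p\in W).
\end{equation}
\end{prop}

\begin{proof}
It suffices to prove \eqref{eq:cusp} for $W=H\in\cH$. Let $J\subset\R[H]$ be the
kernel of the semisimplification of $\rho_0|_H$. All the $\rho_t|_H$ have the
same character, hence the same semisimplification. So $\rho_t(J^n)=0$, where $n$
is the dimension of $\rho_t$. In a finitely generated algebra, an ideal of finite
codimension is finitely generated as a left ideal, so its powers have finite
codimension too.

Let $V$ be the space of functions on $H$ that annihilate $J^n$ and are
$O(\|\rho_0(p)\|)$. It is finite dimensional, and it contains the matrix entries
of every $\rho_t|_H$. Choose finitely many $p_j\in H$ and $\varphi_j\in V$ such
that $\varphi=\sum_j\varphi(p_j)\varphi_j$ for all $\varphi\in V$. Then
$\rho_z(p)=\sum_j\varphi_j(p)\rho_z(p_j)$ for real $z$, and hence for all $z$.
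This gives \eqref{eq:cusp}.

Suppose that \eqref{eq:equi} fails along sequences $z_l\to0$ and $\g_l$. Take $R$
and $W=W(T)$ from Lemma \ref{lem:factor} for $\rho_0$. Let $T_l\to\infty$ so
slowly that $C|z_l|\to0$, where $C$ is the constant of \eqref{eq:cusp} for
$W(T_l)$. For large $l$ we have $\g_l\notin W(T_l)$, so $\g_l=g_1\cdots g_k$ as
in that lemma. There are real unit vectors $u_j,w_j$ such that, uniformly in $j$,
\[
\frac{\rho_z(g_j)}{\|\rho_0(g_j)\|}=u_jw_j^{\sf T}+o(1)\quad
\text{for }z\in\{0,z_l\},\qquad |w_j^{\sf T}u_{j+1}|\ge\tfrac12e^{-R}.
\]
Pass to a subsequence along which $u_1\to u$ and $w_k\to w$.

Let $v\in\C^n$ satisfy $w^{\sf T}v\ne0$. By downward induction on $j$, the
direction of $\rho_z(g_j\cdots g_k)v$ is within $o(1)$ of $u_j$. The errors do
not accumulate: any unit vector $v'$ with
$|w_j^{\sf T}v'|\ge\frac14e^{-R}$ is sent to a direction within the same $o(1)$
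of $u_j$. So every projective limit of $\rho_z(\g_l)$ has image $\C u$. By the
same argument, its transpose has image $\C w$. Thus $[\rho_{z_l}(\g_l)]$ and
$[\rho_0(\g_l)]$ both converge to $[uw^{\sf T}]$, a contradiction.
\end{proof}

\subsection{The Pressure Metric and Manhattan Curves}

\begin{proof}[Proof of Theorem \ref{C}]
(1) Suppose $\delta(u_0)<\infty$. Then $f_{u_0}$ is proper and bounded below,
$\delta(u_0)>0$, and $\delta(u_0)a\in\cC$. By Theorem \ref{thm:gap} and
Proposition \ref{prop:equi}, we may apply Theorem \ref{thm:P} at $F_{u_0}$. The
convex function $s\mapsto\P(sf_{u_0})$ vanishes at $\delta(u_0)$ and is negative
to the right of it. So $D\P(F_{u_0})[f_{u_0}]<0$. The implicit function theorem,
applied to $\P(sf_u)=0$, shows that $\delta$ is finite and analytic near $u_0$.

Now apply Theorem \ref{thm:P} to the family of $2m$-tuples $(\rho_u,\rho_{u'})$,
near any given pair of parameters. Differentiate the formula
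$Q=(\text{holomorphic})/(1-e^\P)$ at $sf_u$ in the directions $f_{u'}$ and $f_u$,
and let $s\downarrow\delta(u)$. This gives
\begin{equation}\label{eq:I}
{\rm I}(u,u')=\frac{D\P(F_u)[f_{u'}]}{D\P(F_u)[f_u]},\qquad
{\rm J}(u,u')=\frac{D\P(F_u)[F_{u'}]}{D\P(F_u)[F_u]} .
\end{equation}
So ${\rm I}$ is analytic. Both $F_u$ and $F_{u'}$ correspond to points of the
Manhattan hypersurface of the $2m$-tuple. By convexity,
$D\P(F_u)[F_{u'}-F_u]\le0$, that is, ${\rm J}\ge1$. If equality holds, the
segment between the two points lies in the hypersurface, so $F_{u'}-F_u$ is
bounded by Theorem \ref{A}. The converse follows from Theorem \ref{thm:P}(3).

(2) Let $u_t$ be an analytic path and put $F_t=F_{u_t}$. This is an analytic path
in $\B$ with $\P(F_t)=0$. Taking all derivatives at $F_0$, we get
$D\P[\dot F]=0$ and $D\P[\ddot F]=-D^2\P[\dot F,\dot F]$. The derivation of
\eqref{eq:I} is also valid in this space $\B$, so
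\[
\|\dot u\|_{\rm P}^2=\frac{D^2\P[\dot F,\dot F]}{-D\P[F_0]} .
\]
Now apply Theorem \ref{thm:P}(2) and (3).

(3) Here we follow the computation in \cite{PS,Kao}. The function $\chi_t(s)$
solves $\P(sF_0+\chi_tF_t)=0$, with $\chi_0=1-s$. One derivative in $t$ gives
$\dot\chi=0$. A second gives
\[
0=(1-s)^2D^2\P[\dot F,\dot F]+\ddot\chi\,D\P[F_0]+(1-s)D\P[\ddot F].
\]
Hence $\ddot\chi=s(s-1)\|\dot u\|_{\rm P}^2$.

(4) Along an infinitesimal conjugation, $\dot f$ is bounded. Then
$D\P[\dot f]=0$, so $\dot\delta=0$ and $\dot F$ is bounded.

Conversely, suppose that $\dot F=\dot\delta f+\delta\dot f$ is bounded. On a
peripheral subgroup, $f$ is unbounded, while $\dot f$ is bounded by
\eqref{eq:cusp}. So $\dot\delta=0$ and $\dot f$ is bounded on $\G$. (Compare the
use of cusps in \cite{BCK,BCKM2}.) If all the $\rho_i(\g)$ are proximal, then
$f_t(\g^n)/n\to a\cdot\ell_t(\g)$ in $C^1$ near $t=0$. Therefore
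$a\cdot\dot\ell(\g)=0$ for all such $\g$.

Fix a loxodromic element $b$, and let $\Pi_i(t)$ be the top spectral projector of
$\rho_{i,t}(b)$. Let $\g$ satisfy $\tr(\Pi_i\rho_i(\g))\ne0$ for all $i$. Then
all the $\rho_i(b^n\g)$ are proximal for large $n$, and, in $C^1$ near $t=0$,
\[
\ell_{i,t}(b^n\g)-n\ell_{i,t}(b)\to\log|\tr(\Pi_i(t)\rho_{i,t}(\g))| .
\]
Let $\mathfrak g$ be the Lie algebra of $G$, and let
$c(\g)=\dot\varrho(\g)\varrho(\g)^{-1}\in\mathfrak g$. We conclude that the
rational function
\[
\Phi(Y,g)=\sum_ia_i\,
\frac{\tr(\dot\Pi_i\tau_i(g))+\tr(\Pi_i\,d\tau_i(Y)\,\tau_i(g))}
{\tr(\Pi_i\tau_i(g))}
\]
vanishes on the subgroup $\{(c(\g),\varrho(\g))\}$ of $\mathfrak g\rtimes G$,
wherever the denominators are nonzero. The same then holds on the Zariski closure
$Z$ of this subgroup.

The subspace $Z\cap\mathfrak g$ is invariant under the Zariski dense group
$\varrho(\G)$, so it is $0$ or $\mathfrak g$. Suppose it is $\mathfrak g$. Since
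$\tr\Pi_i=1$ and $\tr\dot\Pi_i=0$, we get
$\Phi(Y,1)=\sum a_i\tr(\Pi_i\,d\tau_i(Y))=0$ for all $Y$. Take for $Y$ the
logarithm of the hyperbolic Jordan component of $\varrho(b)$. This gives
$a\cdot\ell(b)=0$. But $f(b^n)=n\,a\cdot\ell(b)+O(1)$ and $f$ is proper, a
contradiction.

So $Z\cap\mathfrak g=0$. The unipotent radical of $Z$ has trivial image in $G$,
so it is trivial. Thus $Z$ is reductive, and its affine action on $\mathfrak g$
has a fixed point. This says that $c$ is a coboundary.
\end{proof}

\subsection{A Family with Discontinuous Entropy}
We use screw parabolics. Gu\'eritaud and Kassel \cite{GK} used similar elements
to produce discontinuities of Lipschitz constants.

\begin{proof}[Proof of Theorem \ref{D}]
Identify $\partial\H^4\setminus\{\infty\}$ with $\C\times\R$. For $|t|<1$ put
\[
p_t(w,s)=(e^{it}w+1,\ s+t).
\]
This Euclidean isometry has no fixed point, so it is parabolic for every $t$. We
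have $|p_t^n(0)|\ge1$ for $n\ne0$. This is clear if $t=0$ or $|nt|\ge1$.
Otherwise the first coordinate has modulus $|\sin(nt/2)/\sin(t/2)|\ge1$. So the
translates of the ball $B=B(0,\frac13)$ under $\langle p_t\rangle$ have disjoint
closures.

Choose a hyperbolic element $b\in{\rm PSL}(2,\R)$ whose extension pairs two
disjoint closed balls inside $B$, centered on the real line. By the Klein--Maskit
combination theorem, sending the generators of $F_2$ to $p_t$ and $b$ defines a
discrete, faithful, geometrically finite representation $\rho_t$. Its parabolic
elements are the conjugates of the nontrivial powers of $p_t$. So the family is
analytic and type-preserving. The image of $\rho_0$ is a finitely generated
Fuchsian group of the second kind, so its entropy is less than $1$ \cite{Bea}.

Now let $t=2\pi/n$, and let $o$ be the point at height $1$ above $0$. Then
$p_t^n$ is the translation by $(0,2\pi)$. So $|p_t^{j+kn}(0)|\le2j+2\pi k$ for
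$j,k\ge0$. Since $2\cosh{\rm dist}(o,p_t^lo)=2+|p_t^l(0)|^2$, we get
\[
A_n:=\sum_{l\ge1}e^{-{\rm dist}(o,bp_t^lo)}\ge e^{-{\rm dist}(o,bo)}
\sum_{1\le j<n}\ \sum_{k\ge0}\frac1{2+(2j+2\pi k)^2}.
\]
The right side tends to infinity with $n$. The elements $bp_t^l$, $l\ge1$,
generate a free semigroup. By the triangle inequality, the Poincar\'e series of
$\rho_t$ at exponent $1$ is at least $\sum_qA_n^q$, which diverges for large $n$.
So the entropy of $\rho_{2\pi/n}$ is at least $1$ for large $n$, and the entropy
is discontinuous at $t=0$.
\end{proof}

\end{document}
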